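\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4,times}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb R^{N\times n}}
\newcommand{\LL}{\mathrm L}
\newcommand{\WW}{\mathrm W}
\newcommand{\CC}{\mathrm C}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\title{Optimal gradient regularity for bounded and H\"older continuous minimizers of autonomous convex variational integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dimension--free gradient regularity of bounded, and of $\CC^{0,\gamma}$, vectorial minimizers of strongly $p$--convex autonomous integrals of $q$--growth. Higher integrability and fractional differentiability hold for all $1<p\le q<\infty$, with an explicit exponent. Examples with smooth integrands show that this exponent is optimal whenever it is below the value corresponding to one full derivative. For $p\ge2$ the resulting threshold for $\WW^{1,q}$ regularity and for higher differentiability is $q=p+2/(1-\gamma)$. We also construct continuous minimizers whose singular set has dimension strictly between $n-2$ and $n-1$.
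\end{abstract}

\section{Introduction and Statement of Results}

This paper concerns the gradient regularity of minimizers of
$$
\mathfrak F(v,O)=\int_O F(Dv(x))\dd x ,
$$
where $O$ is an open subset of a domain $\Omega\subset\R^n$ and $v\colon\Omega\to\R^N$. Put $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The only conditions imposed on the $\CC^1$ integrand $F\colon\M\to\R$ are
$$
F(\xi)\le L(|\xi|^q+1), \eqno{\rm (H1)}
$$
$$
\xi\mapsto F(\xi)-\ell\langle\xi\rangle^p\quad\mbox{is convex}, \eqno{\rm (H2)}
$$
with $L,\ell>0$ and $1<p\le q<\infty$. In particular $F''$ is not bounded from above. Differentiability of the gradient is measured through $V(\xi)=\langle\xi\rangle^{(p-2)/2}\xi$.

\begin{definition}
A map $u\in\WW^{1,1}_\loc(\Omega,\R^N)$ is a local $F$--minimizer if $F(Du)\in\LL^1_\loc(\Omega)$ and $\mathfrak F(u,O)\le\mathfrak F(u+\phi,O)$ whenever $O\Subset\Omega$ and $\phi\in\WW^{1,p}_0(O,\R^N)$.
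\end{definition}

The theory of such integrals goes back to Marcellini \cite{m89,m91}, and its gradient estimates come with a restriction on the gap between $p$ and $q$. Under (H1), (H2), Carozza, Kristensen and Passarelli di Napoli \cite{ckp14} used convex duality to obtain higher integrability for $q$ below the Sobolev conjugate of $p$, and $V(Du)\in\WW^{1,2}_\loc$ for $q<np/(n-1)$. Wider ranges are known under additional bounds on $F''$ \cite{sch,dkk}; see \cite{elm} for earlier work. All these ranges shrink to $q=p$ as $n\to\infty$. The examples of Giaquinta and Marcellini \cite{gia,m91} show that they must, but those minimizers are unbounded.

For bounded minimizers one has conditions that do not involve $n$, as in Choe's scalar result \cite{choe}. In the vectorial case with $p\ge2$, higher differentiability was proved in \cite{ckp11} for $q<p+1$, and for $q<p+2$ if $F''$ has growth of order $q-2$. For $\CC^{0,\gamma}$ minimizers De Filippis and Mingione \cite[Theorem 2]{dm} obtained $u\in\WW^{1,q}_\loc$ when
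\begin{equation}\label{dm}
q<p+\min\Bigl\{1,\frac p2\Bigr\}\frac{\min\{1,2\gamma\}}{1-\gamma}.
\end{equation}
To our knowledge it has remained open what the true thresholds under (H1), (H2) are, and whether any gradient regularity survives beyond them. We answer both questions.

Let $0\le\gamma<1$, where $\CC^{0,0}$ is understood as $\LL^\infty$, and define
\begin{equation}\label{beta}
\beta_0=\frac{\min\{q-p,\;p+\gamma(q-p)\}}{(1-\gamma)(q-p)-1},\qquad
\beta=\min\Bigl\{\beta_0,\frac2{1-\gamma}\Bigr\},
\end{equation}
with $\beta_0=\infty$ if $(1-\gamma)(q-p)\le1$. Note that $\beta>0$ for all $p$, $q$, $\gamma$.

\begin{theorem}\label{th1}
Let $F$ be $\CC^1$ and satisfy (H1), (H2) with any $1<p\le q<\infty$. If $u\in\CC^{0,\gamma}_\loc(\Omega,\R^N)$ is a local $F$--minimizer, then
$$
Du\in\LL^r_\loc\ \mbox{ for }r<p+\beta,\qquad V(Du)\in\WW^{s,2}_\loc\ \mbox{ for }0<s<\tfrac12(1-\gamma)\beta .
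$$
If $\beta_0>2/(1-\gamma)$, then $V(Du)\in\WW^{1,2}_\loc$.
\end{theorem}

\begin{theorem}\label{th2}
Assume $\beta_0<2/(1-\gamma)$ and let $\eps>0$. For every sufficiently large $n$ there are $N$, a $\CC^\infty$ integrand $F$ satisfying (H1), (H2), and a local $F$--minimizer $u\in\CC^{0,\gamma}$ such that
$$
Du\notin\LL^{p+\beta+\eps}_\loc,\qquad V(Du)\notin\WW^{s,2}_\loc\ \mbox{ for }s>\tfrac12(1-\gamma)(\beta+\eps).
$$
\end{theorem}

Solving the inequalities $\beta_0>2/(1-\gamma)$ and $\beta>q-p$ gives the thresholds.

\begin{corollary}\label{cor}
Put $p_0=\min\{p,2\}$. Under (H1), (H2), every $\CC^{0,\gamma}$ local minimizer satisfies
\begin{align*}
V(Du)\in\WW^{1,2}_\loc\quad&\mbox{if}\quad (1-\gamma)(2-\gamma)(q-p)<2+(1-\gamma)p_0,\\
u\in\WW^{1,q}_\loc\quad&\mbox{if}\quad (1-\gamma)(q-p)^2-(1+\gamma)(q-p)<p_0 .
\end{align*}
Each assertion fails in all large dimensions if its inequality is strictly reversed. For $p\ge2$ both conditions read
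$$
q<p+\frac2{1-\gamma}.
$$
\end{corollary}

Thus the bound $q<p+2$ for bounded minimizers with $p\ge 2$ needs no assumption on $F''$, and under (H1), (H2) it is optimal. For $p<2$ the two thresholds are different: when $\gamma=0$ they are $q=1+\frac32p$ and $q=p+\frac12(1+\sqrt{1+4p})$.

When $V(Du)\in\WW^{1,2}_\loc$, the set of points at which $|Du|$ tends to infinity has Hausdorff dimension at most $n-2$, see \cite{giu}. The construction behind Theorem \ref{th2} shows that this familiar bound is lost together with higher differentiability.

\begin{theorem}\label{th3}
Let $n\ge4$, $p\ge\frac32$ and $q-1>9(p-1)$. There are $N$, a $\CC^\infty$ integrand satisfying (H1), (H2), and a H\"older continuous local minimizer $u$ with the following properties. It is smooth outside a relatively closed set $\Sigma$, $|Du(x)|\to\infty$ as $x$ approaches $\Sigma$, and
$$
\dim_{\mathcal H}\Sigma=n-\frac{\sqrt{q-1}+\sqrt{p-1}}{\sqrt{q-1}-\sqrt{p-1}}>n-2 .
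$$
\end{theorem}

The proof of Theorem \ref{th1} combines difference quotients with duality, as in \cite{ckp14}. The new point is that we estimate the full convexity defect of $F$ between $Du(x)$ and $Du(x+h)$, and not only its lower bound $|V(Du(x+h))-V(Du(x))|^2$. The defect controls the tail of the stress $F'(Du)$, and the tail of the stress in turn controls the defect.

For the examples we prescribe the map and its stress first and find the integrand afterwards, a strategy used by \v Sver\'ak and Yan \cite{sy} and by Mooney and Savin \cite{ms}. As in \cite{gia,m91}, the singularities lie on lines, along which the stress is carried in from the boundary. The new mechanism is a cascade. A large stress sustains a thin oscillation with a larger gradient, and inside that oscillation the stress is focused to the largest size that (H1) permits. Scalar continuous non--Lipschitz minimizers were recently constructed by De Filippis \cite{df} by other means.

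Optimality here is meant in the dimension--free sense: we do not determine the best exponent for a fixed $n$. We also leave open the cases of equality in Corollary \ref{cor}, and we claim no upper bound on $F''$ in the examples.

\section{Preliminaries}

The letters $c$, $C$ denote positive constants that may change from line to line. We write $\lesssim$ and $\approx$ for inequalities up to such constants. For a differentiable function $H$ put
$$
H(\eta|\xi)=H(\eta)-H(\xi)-\langle H'(\xi),\eta-\xi\rangle .
$$
For $\lambda>0$ let $E_\lambda(\xi)=(\lambda^2+|\xi|^2)^{p/2}$, $E=E_1$, and
$$
\D_\lambda(\xi,\eta)=(\lambda+|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,\qquad
\varphi_\lambda(s)=\int_0^s(\lambda+t)^{p-2}t\dd t .
$$
The function $\varphi_\lambda$ is convex and $\varphi_\lambda(s)\approx(\lambda+s)^{p-2}s^2$. It is standard, see \cite[Chapter 8]{giu}, that
\begin{equation}\label{equiv}
E_\lambda(\eta|\xi)\approx\D_\lambda(\xi,\eta)\approx\varphi_{\lambda+|\xi|}(|\xi-\eta|),\qquad |V(\xi)-V(\eta)|^2\approx\D_1(\xi,\eta).
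\end{equation}
An integrand satisfying (H1), (H2) is bounded below, and we take it to be nonnegative. With $F^*$ its polar, we have $F(\eta|\xi)\gtrsim\D_1(\xi,\eta)$ and
\begin{equation}\label{polar}
|F'(\xi)|\lesssim\langle\xi\rangle^{q-1},\quad F^*(\zeta)\ge c|\zeta|^{q'}-C,\quad \langle F'(\xi),\xi\rangle=F(\xi)+F^*(F'(\xi)).
\end{equation}

The next two lemmas are needed for the examples. Let $Q(y)$ be the vector of all monomials of degree at most two in $y\in\R^m$, where $m\ge2$.

\begin{lemma}\label{marker}
If $\omega$ is smooth, then on $\{\omega>0\}$ the map $D(\omega Q)$ is a nowhere vanishing injective immersion.
\end{lemma}

\begin{proof}
Among its entries are $\nabla\omega$ and $y\otimes\nabla\omega+\omega I$, so it does not vanish. Suppose it takes the same value at $y$ and $y'$. Then $(y-y')\otimes\nabla\omega(y)=(\omega(y')-\omega(y))I$, and both sides vanish because $m\ge2$. Hence either $y=y'$, or $\nabla\omega=0$ at both points. In the second case $DQ(y)=DQ(y')$, and again $y=y'$. The same argument for a directional derivative gives the immersion property.
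\end{proof}

The following extension lemma is in the spirit of \cite{ms,am}. We use the theorem of Kirchheim and Kristensen \cite{kk} that the convex envelope of a $\CC^1$ function on $\R^d$ which tends to $+\infty$ at infinity is $\CC^1$.

\begin{lemma}\label{ext}
Let $\mathcal M\subset\R^d$ be a smooth embedded submanifold that is closed as a set. Let $a_\xi$ be affine functions depending smoothly on $\xi\in\mathcal M$. Assume that $G=\sup_\xi a_\xi$ is finite and that $G(\xi)=a_\xi(\xi)$ on $\mathcal M$. Then for each $\ell>0$ there is a smooth convex function $H\le G+\ell E+C$ having at each $\xi\in\mathcal M$ the same value and gradient as $a_\xi+\ell E$.
\end{lemma}

\begin{proof}
Let $b_\xi$ be the affine function tangent to $a_\xi+\frac\ell2E$ at $\xi$, and let $G_0=\sup_\xi b_\xi$. Then
$$
b_{\xi'}(\zeta)\le G(\zeta)+\tfrac\ell2E(\zeta)-\tfrac\ell2E(\zeta|\xi').
$$
So when $\zeta$ and $\xi\in\mathcal M$ range over a compact set, only bounded $\xi'$ matter in the supremum, and for those
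$$
b_{\xi'}(\zeta)-b_\xi(\zeta)\le-c|\xi-\xi'|^2+C|\xi-\xi'||\zeta-\xi|\le C|\zeta-\xi|^2 .
$$
Replace $G_0$ by $\max\{G_0,|\cdot|-C\}$, with $C$ so large that nothing changes near $\mathcal M$. Locally near $\mathcal M$ we have the smooth majorants $b_{\pi\zeta}(\zeta)+C|\zeta-\pi\zeta|^2$, where $\pi$ is the nearest point projection. A partition of unity therefore gives a smooth function between $G_0$ and $G_0+1$ that equals $G_0$ on $\mathcal M$. Its convex envelope $G_1$ is $\CC^1$ and is tangent to $b_\xi$ at each $\xi\in\mathcal M$.

Take a locally finite family of charts in which $\mathcal M$ is flat or absent, with a subordinate partition of unity $(\zeta_i)$. In the $i$-th chart mollify $G_1$, first in the tangential variables and then, at a much smaller scale, in the normal variables. The result is $\CC^1$--close to $G_1$. Its Hessian in the original coordinates is $\ge-o(1)$, because it is an average of compositions of $G_1$ with maps $\CC^2$--close to the identity. Its value and normal derivative along $\mathcal M$ are $\CC^2$--close to those of $G_1$, which are smooth. Subtracting a $\CC^2$--small function that is affine in the normal variables, we obtain $G^i$ with exactly the value and gradient of $G_1$ on $\mathcal M$. If the approximations are fine enough, then $H=\sum\zeta_iG^i+\frac\ell2E$ is convex and has the required properties.
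\end{proof}

\section{Proof of Theorem \ref{th1}}

Throughout this section $u$ is as in Theorem \ref{th1}, and
$$
g=1-\gamma,\quad z=Du,\quad\sigma=F'(z),\quad e_h(x)=F\bigl(z(x+h)\,|\,z(x)\bigr)\ge0 .
$$
We write $\Delta^2_hv(x)=v(x+h)+v(x-h)-2v(x)$. We begin with a Caccioppoli inequality. The integrability of the stress in it is in the spirit of \cite{ckp14,ckp15}.

\begin{proposition}\label{cacc}
We have $\sigma\in\LL^{q'}_\loc$. If $\eta=\zeta^k$ with $\zeta\in\CC_c^\infty(\Omega;[0,1])$ and an integer $k\ge q$, then for small $h$
\begin{equation}\label{cac}
\int\eta\,(e_h+e_{-h})\le\int F(z)\,\Delta_h^2\eta+\int|\sigma|\,|\Delta^2_hu|\,|D\eta| .
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi$ be $0$ or $u(\cdot\pm h)$, let $0<\tau<1$, and put $\phi=\eta(\tau\psi-u)$. Where $\eta>0$,
$$
D(u+\phi)=(1-\eta)Du+\eta\tau D\psi+\eta(1-\tau)\frac{(\tau\psi-u)\otimes D\eta}{(1-\tau)\eta}.
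$$
Since $|D\eta|^q\lesssim\eta^{q-1}$ and $u$ is locally bounded, convexity and (H1) show that $u+\phi$ has locally finite energy. The quotients $(F(z+sD\phi)-F(z))/s$, $0<s\le1$, are thus integrable, and their integrals are nonnegative by minimality. They decrease to $\langle\sigma,D\phi\rangle$ as $s\searrow0$. Hence $\langle\sigma,D\phi\rangle$ is integrable with nonnegative integral.

For $\psi=0$, \eqref{polar} and Young's inequality give $-\langle\sigma,D\phi\rangle\ge\frac12\eta\langle\sigma,z\rangle-C$. Therefore $\langle\sigma,z\rangle\in\LL^1_\loc$ and $\sigma\in\LL^{q'}_\loc$. For the other choices of $\psi$ it now follows that $\eta\langle\sigma,D\psi\rangle$ is integrable, and letting $\tau\to1$ yields
$$
-\int\eta\langle\sigma,D\psi-z\rangle\le\int\langle\sigma,(\psi-u)\otimes D\eta\rangle .
$$
Add these inequalities for $\psi=u(\cdot\pm h)$, and add $\int\eta\,\Delta_h^2F(z)=\int F(z)\Delta_h^2\eta$ to both sides.
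\end{proof}

Call $b\in[\gamma,2]$ \emph{admissible} if for every ball $B\Subset\Omega$ we have $\int_Be_h\lesssim|h|^b$ for small $h$. By \eqref{cac}, $b=\gamma$ is admissible. Put $S=(1+|\sigma|)^{1/(q-1)}$, so that $S\lesssim\langle z\rangle$.

\begin{lemma}\label{tail}
If $b$ is admissible, then $S\in\LL^r_\loc$ for $r<q+b/g$, and $z\in\LL^r_\loc$ for $r<p+b/g$. The assertion about $z$ holds already if $\int_B|V(z(\cdot+h))-V(z)|^2\lesssim|h|^b$ on all balls $B\Subset\Omega$.
\end{lemma}

\begin{proof}
Let $\lambda$ be large, let $\phi$ be a standard mollifier at scale $\lambda^{-1/g}$, and put $\bar z=\phi*z$. Then $|\bar z|\le C_0\lambda$ on $B$, since $u\in\CC^{0,\gamma}_\loc$. By Jensen's inequality and \eqref{polar},
$$
\int e_h\,\phi(h)\dd h\ge F(\bar z|z)=F(\bar z)+F^*(\sigma)-\langle\sigma,\bar z\rangle\ge\lambda^q\quad\mbox{where }S>C_1\lambda .
$$
Integration over $B$ gives $|B\cap\{S>C_1\lambda\}|\lesssim\lambda^{-q-b/g}$. Similarly, by \eqref{equiv},
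$$
\int|V(z(\cdot+h))-V(z)|^2\phi(h)\dd h\gtrsim\varphi_{1+|z|}(|z-\bar z|)\gtrsim\lambda^p\quad\mbox{where }|z|>2C_0\lambda ,
$$
and so $|B\cap\{|z|>2C_0\lambda\}|\lesssim\lambda^{-p-b/g}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}: Conclusion]
Let $|h|\le r$, with $r$ small, and put $\delta(x)=\frac12\int_{-1}^1|z(x+sh)-z(x)|\dd s$. Then
$$
|\Delta_h^2u|\lesssim\min\{r^\gamma,r\delta\},\qquad\varphi_{1+|z|}(\delta)\lesssim\int_{-1}^1e_{sh}\dd s .
$$
For $A\ge1$, $\eps>0$ and $k=\max\{2,p'\}$, Young's inequality gives
$$
A|\sigma|\min\{r^\gamma,r\delta\}\le\eps\,\varphi_{1+|z|}(\delta)+C_\eps A^kY,
$$
where
$$
Y=\begin{cases}
\min\bigl\{r^\gamma|\sigma|,\ (r|\sigma|)^{p'},\ r^2|\sigma|^2\langle z\rangle^{2-p}\bigr\}&\mbox{if }p\ge2,\\[2pt]
\min\bigl\{r^\gamma|\sigma|,\ (r|\sigma|)^{p'}+r^2|\sigma|^2\langle z\rangle^{2-p}\bigr\}&\mbox{if }p<2.
\end{cases}
$$
Consider concentric balls $B_\varrho\subset B_{\varrho'}\subset B_R\Subset\Omega$. The function $I(\varrho)=\sup_{|h|\le r}\int_{B_\varrho}e_h$ is bounded, and by \eqref{cac}
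$$
I(\varrho)\le\tfrac12I(\varrho')+\frac C{(\varrho'-\varrho)^k}\Bigl(r^2+\int_{B_R}Y\Bigr).
$$
The usual iteration \cite[Lemma 6.1]{giu} absorbs the first term on the right. Hence $b'\in[\gamma,2]$ is admissible as soon as $Y\le r^{b'}Y_0$ with $Y_0\in\LL^1_\loc$ independent of $r$.

We bound the minima by weighted geometric means and use Lemma \ref{tail} with an admissible $b$.

\emph{Case 1: $b'\le p'$.} Here
$$
\min\{r^\gamma|\sigma|,(r|\sigma|)^{p'}\}\le r^{b'}S^{(q-1)(gp+b')/(1+g(p-1))}.
$$
The power of $S$ is locally integrable if its exponent is less than $q+b/g$. For $b'=b$ this condition is
\begin{equation}\label{c1}
\frac bg\bigl(g(q-p)-1\bigr)<p+\gamma(q-p).
\end{equation}
If $p<2$ we must also estimate, with $\theta=(b'-\gamma)/(2-\gamma)$,
$$
\min\{r^\gamma|\sigma|,r^2|\sigma|^2\langle z\rangle^{2-p}\}\le r^{b'}S^{(q-1)(1+\theta)}\langle z\rangle^{(2-p)\theta}.
$$
By H\"older's inequality the last product is locally integrable if
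$$
\frac{(q-1)(1+\theta)}{q+b/g}<1-\frac{(2-p)\theta}{p+b/g}.
$$
For $b'=b$ the right--hand side equals $(1+\theta)(1+g(p-1))/(gp+b)$, so the condition is again \eqref{c1}.

\emph{Case 2: $p>2$ and $p'\le b'\le2$.} Since $\langle z\rangle^{2-p}\lesssim S^{2-p}$, the last two entries in $Y$ give $Y\lesssim r^{b'}S^{p+b'(q-p)}$. This suffices if $p+b'(q-p)<q+b/g$, which for $b'=b$ is
\begin{equation}\label{c2}
\frac bg\bigl(g(q-p)-1\bigr)<q-p .
\end{equation}

Both \eqref{c1} and \eqref{c2} hold when $b<g\beta_0$. Let $b^*$ be the supremum of the admissible numbers. If $b^*<g\beta$, then by continuity the relevant conditions hold for some admissible $b$ close to $b^*$ and some $b'>b^*$, which is a contradiction. So every $b\in[\gamma,g\beta)$ is admissible. If $g\beta_0>2$, one more step with $b$ close to $2$ shows that $b'=2$ is admissible. Since $|V(z(\cdot+h))-V(z)|^2\lesssim e_h$, the theorem follows from Lemma \ref{tail} and the characterization of $\WW^{1,2}$ and of Nikolskii spaces by differences.
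\end{proof}

\section{Proof of Theorem \ref{th2}}

We write $n=m+1$, $x=(y,t)\in\R^m\times\R$ and $g=1-\gamma$. Unless otherwise stated, balls are in $\R^m$. A \emph{triple} $(w,\theta,\Phi)$ consists of a map $w$, a matrix field $\theta$ of the same size as $Dw$, and a function $\Phi$. To it we associate
$$
\B(y,y')=\Phi(y')-\Phi(y)-\langle\theta(y),Dw(y')-Dw(y)\rangle,\qquad\Phi^*=\langle\theta,Dw\rangle-\Phi .
$$
One should think of $\Phi$ as $F(Dw)$ and of $\theta$ as $F'(Dw)$.

\begin{definition}
Fix $\nu>1$ and $\kappa>0$, and put $\Lambda=\lambda^\nu$, $r=\lambda^{-\kappa}$. A family of cells consists, for each large $\lambda$, of a smooth triple vanishing outside $B_1$, with a fixed number of rows, and an open set $P\subset B_1$. We require, with constants independent of $\lambda$:
\begin{itemize}
\item[(C1)] $\B(y,y')\gtrsim\D_\lambda(Dw(y),Dw(y'))$ for all $y,y'\in\R^m$;
\item[(C2)] $|Dw|\lesssim\Lambda$, $\ \Phi+\Phi^*\lesssim\Lambda^q$, $\ \int\Phi\lesssim\lambda^q$, and $|\theta|+r^{-1}|\dv\theta|\lesssim(\lambda^q+\Phi^*)^{1/q'}$;
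\item[(C3)] on $P$ the fields $Dw,\theta,\Phi$ are constant, $|Dw|\gtrsim\Lambda$, and $\Phi^*\gtrsim\Lambda^q$.
\end{itemize}
\end{definition}

Taking one of the points in (C1) outside $B_1$ shows that $\Phi,\Phi^*\gtrsim\D_\lambda(0,Dw)$.

Given a family of cells and a large $\lambda_0$, put $\lambda_j=\lambda_0^{\nu^j}$, $r_j=\lambda_j^{-\kappa}$ and $P_0=B_1$. Suppose $P_j$ has been defined. Choose a nonempty finite family of disjoint closed balls $\bar B_{2r_j}(y_\alpha)\subset P_j$. In each of them place the cell with parameter $\lambda_j$, rescaled as
$$
r_jw\Bigl(\frac{y-y_\alpha}{r_j}\Bigr),\qquad\theta\Bigl(\frac{y-y_\alpha}{r_j}\Bigr),\qquad\Phi\Bigl(\frac{y-y_\alpha}{r_j}\Bigr).
$$
Let $(w_j,\theta_j,\Phi_j)$ be the sum of these copies, and let $P_{j+1}$ be the union of the copies of $P$. The set $Z=\bigcap P_j$ is compact.

\begin{proposition}\label{real}
Assume $\kappa<q-1$, $g\kappa>\nu$, and $|P_j|\le\lambda_j^{-q-\eps}$ for some $\eps>0$ and all large $j$. If $\lambda_0$ is large enough, there are a $\CC^\infty$ integrand $F$ satisfying (H1), (H2) and a local $F$--minimizer $u\in\CC^{0,\gamma}$ on $\Omega=B_2\times(-1,1)$. It is smooth outside $Z\times(-1,1)$, and
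\begin{equation}\label{low}
|Du|\gtrsim\lambda_j+|Dw_j|\quad\mbox{on }(P_j\setminus P_{j+1})\times(-1,1),\quad j\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Superposition.} Fix an integer $K\ge2$ with
$$
\nu^{K-1}(p-1)>q,\qquad\nu^{K-1}(q-1-\kappa)>q-1 .
$$
We use $2K$ blocks of rows and regard $w_j$ and $\theta_j$ as taking values in block number $j\bmod2K$. Let $\chi_k$ be a smooth cut--off function that vanishes on the balls $B_{r_k}(y_\alpha)$ of generation $k$, equals $1$ outside the balls $B_{2r_k}(y_\alpha)$, and satisfies $|\nabla\chi_k|\lesssim1/r_k$. Define
$$
U=\sum_jw_j,\qquad z=DU,\qquad\theta=\sum_j\chi_{j+K}\theta_j,\qquad\Phi=\sum_j\Phi_j .
$$
These fields are smooth outside $Z$. The $\CC^{0,\gamma}$ norm of $w_j$ is $\lesssim\lambda_{j+1}r_j^g$, which is summable. Moreover $\int(|Dw_j|^p+\Phi_j)\lesssim\lambda_j^q|P_j|$. So the series for $U$ converges in $\CC^{0,\gamma}\cap\WW^{1,p}$, and $\Phi\in\LL^1$.

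Say that $y$ has depth $i\ge1$ if $y\in P_i\setminus P_{i+1}$, and depth $0$ if $y\notin P_1$. At depth $i$ the triples with $j>i$ vanish, and those with $j<i$ take their values from (C3). Only the indices $i-K\le j\le i$ contribute to $\theta$, and $\chi_{j+K}=1$ for $j>i-K$. Put $T=\lambda_i^q+\Phi_i^*$. For $i\ge1$ we claim
\begin{equation}\label{size}
|z|\approx\lambda_i+|Dw_i|,\qquad\Phi\gtrsim|z|^p,\qquad\Phi^*\approx T\gtrsim|z|^p,\qquad|\theta|+|\dv\theta|\lesssim T^{1/q'} .
\end{equation}
The first two relations follow from the terms $j=i-1$ and $j=i$, since the remaining terms of $z$ are $O(\lambda_{i-1})$. The last one follows from (C2), because the only additional term in the divergence is $\theta_{i-K}\nabla\chi_i$, and this is $O(\lambda_i^{q-1})$ by the choice of $K$. Finally
$$
\Phi^*=\Phi_i^*+\Phi_{i-1}^*+O(\lambda_{i-1}T^{1/q'}),
$$
where $\Phi^*_{i-1}\approx\lambda_i^q$ and the error is at most $C\lambda_{i-1}T/\lambda_i$. At depth $0$ all the fields are bounded.

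\emph{Step 2: Convexity.} We claim that the triple $(U,\theta,\Phi)$ satisfies
\begin{equation}\label{glob}
\B(y,y')\gtrsim\D_1(z,z'),\qquad z=z(y),\ z'=z(y'),\quad y,y'\notin Z .
\end{equation}
Let $y$ have depth $i$ and $y'$ depth $k$.

If $k\ge i+K$, then by \eqref{size} and the choice of $K$,
$$
\B\ge c|z'|^p-C\lambda_{i+1}^q-C\lambda_{i+1}^{q-1}|z'|\gtrsim|z'|^p .
$$
If $k\le i-K$, then
$$
\B=\Phi(y')+\Phi^*(y)-\langle\theta(y),z'\rangle\ge cT-CT^{1/q'}\lambda_{k+1}\gtrsim T\gtrsim|z|^p .
$$
In both cases \eqref{glob} follows.

Now let $|i-k|<K$. The fields $Dw_j$ and $\Phi_j$ agree at the two points unless $j$ lies between $i$ and $k$, endpoints included. These indices, and those contributing to $\theta(y)$, lie in $[i-K,i+K)$, so different indices use different blocks. Thus $\B$ is the sum of the corresponding expressions for the individual triples, and by (C1)
$$
\B\gtrsim\sum_j\D_{\lambda_j}(Dw_j(y),Dw_j(y')).
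$$
This bound is symmetric in $y$, $y'$. If $k=i$ it gives \eqref{glob} at once. If $k>i$, put $d_j=|Dw_j(y)-Dw_j(y')|$ and $d=d_k+d_{k-1}$. The terms $j=k-1,k$ are together $\gtrsim\varphi_{\lambda_k}(d)$. On the other hand $1+|z|+|z'|\approx\lambda_k+d$ and $|z-z'|\lesssim d$. For the last inequality note that $d_{k-1}\gtrsim\lambda_k$ if $k>i+1$. This proves \eqref{glob}.

\emph{Step 3: The map and its stress.} Let $\omega$ be smooth and positive on $\R^m\setminus Z$ and equal to $1$ outside $B_2$. Define
$$
u(y,t)=\bigl(U(y),\,v^0(y),\,v^1(y,t)\bigr),\qquad v^0=\omega Q,\quad v^1=t\,D_yv^0 .
$$
By Lemma \ref{marker}, $Du$ is an injective immersion of $(\R^m\setminus Z)\times\R$; the coordinate $t$ is recovered from $D_yv^1=tD_y^2v^0$. It is also proper, since $|z|\to\infty$ at $Z$. Its image $\mathcal M$ is therefore a closed embedded submanifold. It lies in the linear space $\mathcal W$ of matrices defined by the relations
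$$
\partial_tU=0,\qquad\partial_tv^0=0,\qquad\partial_tv^1=D_yv^0 .
$$

We regard $z$ and $\theta$ as matrices of the size of $Du$ by adding zeros. By \eqref{size} and \eqref{glob} we can fix $\ell>0$ so small that $\Gamma=\Phi-2\ell E(z)$ and $\tau=\theta-2\ell E'(z)$ satisfy
\begin{equation}\label{gam}
\Gamma(y')\ge\Gamma(y)+\langle\tau(y),z'-z\rangle,\qquad\langle\tau,z\rangle-\Gamma\ge cT-C,\qquad|\tau|\lesssim T^{1/q'} .
\end{equation}

Near $Z$ take $\omega=\sum\eps_k\omega_k$, where $(\omega_k)$ is a locally finite partition of unity on $\R^m\setminus Z$. If the $\eps_k>0$ are small enough, then $v^0$, $v^1$ and $\mathcal R=2\ell(E'(Du)-E'(z))$, extended by zero, are $\CC^2$ across $Z\times[-2,2]$.

The space $\mathcal W^\perp$ consists of the matrices whose $t$--column is arbitrary, whose $(v^0,y)$ entries are the negatives of their $(v^1,t)$ entries, and whose other entries vanish. We can therefore solve $\dv\mathcal N^1=-\dv\mathcal R$ with values in $\mathcal W^\perp$ by integrating from $t=0$, first in the rows of $U$ and $v^1$ and then in those of $v^0$. The field $\sigma^1=\mathcal R+\mathcal N^1$ is divergence--free and locally bounded for $|t|\le2$, and smooth where $y\notin Z$.

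Let $\mathcal N^0\in\mathcal W^\perp$ have $(U,t)$ entries $-t\dv\theta$ and no others. Put $\mathcal N=\zeta\,(\mathcal N^0+\mathcal N^1)$, where $\zeta\in\CC_c^\infty(B_3\times(-2,2))$ equals $1$ on $\Omega$. Then $|\mathcal N|\lesssim T^{1/q'}$.

\emph{Step 4: The integrand.} For $x=(y,t)$ with $y\notin Z$ let
$$
a_x(\xi)=\Gamma(y)+\langle\tau(y)+\mathcal N(x),\xi-Du(x)\rangle .
$$
By \eqref{gam} and $\mathcal N\perp\mathcal W$ we have $a_x(Du(x'))\le\Gamma(y')=a_{x'}(Du(x'))$ and
$$
a_x(\xi)\le CT^{1/q'}|\xi|-cT+C\le C(1+|\xi|^q).
$$
Let $H$ be given by Lemma \ref{ext}, and put $F=H+\ell E$. Then $F$ is smooth and satisfies (H1), (H2). In $\Omega$, for $y\notin Z$,
$$
F(Du)=\Phi+O(1),\qquad F'(Du)=\theta+\mathcal N^0+\sigma^1 .
$$
In particular $u$ has finite energy, and \eqref{low} holds by \eqref{size}.

\emph{Step 5: Minimality.} Define $\theta^k$ like $\theta$, but omitting the $\theta_j$ and the factors $\chi_j$ with $j\ge k$. It is smooth, equals $\theta$ outside $P_k$, and is constant on $P_k$. Define $\sigma^k$ like $F'(Du)$, with $\theta^k$ in place of $\theta$, also in $\mathcal N^0$. Then $\sigma^k$ is bounded and divergence--free in $\Omega$, and it equals $F'(Du)$ outside $\Omega_k=P_k\times(-1,1)$.

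Pick $y_k\in P_k$ outside the balls $\bar B_{2r_k}(y_\alpha)$, and put $\xi_k=Du(y_k,0)$. On $\Omega_k$ both $F'(\xi_k)$ and $\sigma^k$ equal $\theta^k+O(1)$. Let $\phi\in\WW^{1,p}_0(\Omega)$. Outside $\Omega_k$ convexity gives
$$
F(Du+D\phi)\ge F(Du)+\langle\sigma^k,D\phi\rangle .
$$
Inside $\Omega_k$ we use the supporting plane at $\xi_k$ and get
$$
F(Du+D\phi)\ge\langle\sigma^k,D\phi\rangle+\langle\theta^k,z-z(y_k)\rangle-C(\lambda_k+|Du|+|D\phi|).
$$
The middle term has integral zero, because on $P_k$ we have $z-z(y_k)=\sum_{j\ge k}Dw_j$, and these $w_j$ have compact support in $P_k$. Also $\int_\Omega\langle\sigma^k,D\phi\rangle=0$. Integrating and letting $k\to\infty$ we obtain $\mathfrak F(u+\phi,\Omega)\ge\mathfrak F(u,\Omega)$.
\end{proof}

We shall need two families of cells, one for each entry of the minimum in $\beta_0$. They share two ingredients.

\medskip\noindent\emph{A function with an extreme gradient.} Let $b\in\CC_c^\infty(B_1)$ satisfy $b(0)>0$ and $|\nabla b|\le\frac12$. Let $k$ be the convolution of $s\mapsto s_+$ with an even mollifier supported in $|s|\le b(0)/2$, so that $k(s)-k(-s)=s$. Put
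$$
w_0=y_1-k(y_1-b)+k(-y_1-b).
$$
Then $w_0\in\CC_c^\infty(B_1)$, and $\nabla w_0=e_1$ on a ball $B_{7a_0}$ with $7a_0<\frac12$. The vector $e_1-\nabla w_0$ is a nonnegative combination of $e_1\pm\nabla b$. Hence
\begin{equation}\label{cone}
\vartheta\cdot(\nabla w_0(y')-e_1)\le0\quad\mbox{for all }y'\mbox{ and all vectors }\vartheta\mbox{ with }\vartheta_1\ge\tfrac12|\vartheta| .
\end{equation}

\medskip\noindent\emph{A focused flux.} Write $y=(y_1,\bar y)$ and let $0<\rho\le d\le a_0$. Take a smooth function $\varrho(y_1)\in[\rho,d]$ with $|\varrho'|\le1$, equal to $\rho$ for $|y_1|\le a_0$ and to $d$ for $|y_1|\ge3a_0$. Fix cut--off functions $\chi\in\CC_c^\infty(-4a_0,4a_0)$, equal to $1$ on $[-3a_0,3a_0]$, and $\psi\in\CC^\infty_c(B_1^{m-1})$, equal to $1$ on $B^{m-1}_{1/2}$. Put
$$
\vartheta_{\rho,d}=\chi(y_1)\Bigl(\frac d\varrho\Bigr)^{m-1}\psi\Bigl(\frac{\bar y}\varrho\Bigr)\Bigl(1,\frac{\varrho'\bar y}\varrho\Bigr).
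$$
Its values are vectors as in \eqref{cone}, and direct calculation gives
\begin{equation}\label{divv}
\dv\vartheta_{\rho,d}=\chi'(y_1)\psi(\bar y/d).
\end{equation}
On the \emph{neck} $\{|y_1|<a_0,\ |\bar y|<\rho/2\}$ it equals $(d/\rho)^{m-1}e_1$, and this is the order of its maximum.

\begin{lemma}\label{first}
Let $1<\nu<q/p$ and $\kappa=q-1-(p-1)\nu$. Let $d\le a_0$ and $\rho$ depend on $\lambda$ and satisfy $(d/\rho)^{m-1}=\Lambda^{q-p}$. Let $P$ be the union of the necks of one or several translates of $\vartheta_{\rho,d}$, with disjoint supports in $B_{6a_0}$. Then there is a family of cells with this $P$ and with $|Dw|\ge\Lambda$ on $B_{7a_0}$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be the sum of the translates. Let $\omega$ be smooth, positive exactly on $B_1$, equal to $1$ on $B_{1/2}$ and to $\exp(-1/(1-|y|^2))$ near the boundary of $B_1$. Put
$$
w=\Lambda\,(w_0,\omega,\omega y),\qquad\Phi=E_\lambda(Dw)-\lambda^p,\qquad\theta=E_\lambda'(Dw)+\Lambda^{p-1}\vartheta,
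$$
where $\vartheta$ is placed in the row of $w_0$. Condition (C1) follows from \eqref{equiv} and \eqref{cone}.

We have $|Dw|\gtrsim\Lambda\omega$, and $|D^2w|\lesssim\Lambda\omega^{1-\eps}$ for each $\eps>0$. Together with \eqref{divv} this gives, also when $p<2$,
$$
|\dv\theta|\lesssim\Lambda^{p-1}=r\lambda^{q-1}.
$$
Next, $\Phi^*\ge\Lambda^p\vartheta_1$ and $\Lambda^{p-1}|\vartheta|\lesssim\Lambda^{q-1}$. Hence $(\Lambda^{p-1}|\vartheta|)^{q'}\lesssim\Phi^*$, and $\Phi^*\ge\Lambda^q$ on $P$. The remaining requirements follow from $\Lambda^p\le\lambda^q$.
\end{proof}

In the second family a gradient of size $\lambda$ is first concentrated to size $\Lambda$, without producing any divergence. This rests on the following lemma. We write $R=\langle y\rangle$ and $R'=\langle y'\rangle$.

\begin{lemma}\label{core}
Let $p>2$ and $0<\delta<1$. If $m$ is large and $a=(1-\delta)m/p$, there is a smooth triple $(W,\Theta,\Psi)$ on $\R^m$ such that $\dv\Theta=0$, $\Psi$ is radial, $\Psi\approx\Psi^*\approx R^{-ap}$,
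$$
|D^kW|\lesssim R^{1-a-k},\qquad|D^k\Theta|\lesssim R^{-a(p-1)-k}\qquad(k\ge0),
$$
and
\begin{equation}\label{dd}
\B(y,y')\gtrsim\mathsf d(y,y'):=\min\{R,R'\}^{-ap}\frac{|y-y'|^2}{(R+R')^2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $b=(p-1)a$, $\hat a=a/m$ and $\hat b=b/m$, so that $\hat a+\hat b=1-\delta$. Let $\hat y=(y,1)/R$, $s=1/R$ and $\tau=\hat y\cdot\hat y'$. For an integer $l$ to be chosen, let
$$
\pi(\tau)=\Bigl(\frac{1+\tau}2\Bigr)^l,\qquad A(y,y')=R^{-b}R'^{-a}\pi(\tau).
$$
Let the components of $W$ be $W^\alpha=R^{1-a}\hat y^\alpha$, for the monomials of degree at most $l+1$. Expanding in powers of $\hat y'$ we can write
$$
A\,(y_jy_i'-y_iy_j')=\sum_\alpha M^\alpha_{ij}(y)W^\alpha(y'),
$$
where $M^\alpha$ is antisymmetric and equals $R^{1-b}$ times a polynomial in $\hat y$. The field $\Theta_i^\alpha=\sum_j\partial_jM_{ij}^\alpha$ is divergence--free, and the derivative bounds are clear.

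The kernel $\mathcal K(y,y')=\langle\Theta(y),DW(y')\rangle$ equals
$$
(m^2-m)A+(m-1)(y\cdot\nabla_yA+y'\cdot\nabla_{y'}A)+\sum_{i,j}(y_jy_i'-y_iy_j')\,\partial_{y_j}\partial_{y_i'}A .
$$
Since $|y|^2/R^2=1-s^2$ and $y\cdot y'/(RR')=\tau-ss'$, it has the form $m^2R^{-b}R'^{-a}k_m(s,s',\tau)$, with $k_m$ a polynomial of degree bounded independently of $m$. As $m\to\infty$, the terms containing derivatives of $\pi$ are of lower order, and $k_m$ converges coefficientwise to
$$
k_\infty=\pi(\tau)\Bigl[\bigl(1-\hat b(1-s^2)\bigr)\bigl(1-\hat a(1-s'^2)\bigr)-\hat a\hat b\,(\tau-ss')^2\Bigr].
$$
Note that $k_\infty(s,s,1)\ge\delta$ for $0\le s\le1$.

For large $m\le\infty$ define positive functions $f_m$, $h_m$ on $[0,1]$ by
$$
h_m(0)=1,\qquad\frac{h_m'(s)}{h_m(s)}=\frac{\partial_{s'}k_m}{k_m}(s,s,1),\qquad f_m(s)h_m(s)=k_m(s,s,1).
$$
Then $\tilde k_m=k_m/(f_m(s)h_m(s'))$ equals $1$, and has vanishing $s'$--derivative, on $\{s=s',\,\tau=1\}$. Moreover $(s-s')^2\le|\hat y-\hat y'|^2=2(1-\tau)$. The functions $f_\infty$, $h_\infty$ do not depend on $l$, so Taylor's formula gives
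$$
\tilde k_\infty\le e^{-l(1-\tau)/2}\bigl(1+C(1-\tau)\bigr)
$$
with $C$ independent of $l$. Fix $l$ such that this is at most $1-\frac13(1-\tau)$. Taylor's formula also gives $|\tilde k_m-\tilde k_\infty|\le o(1)(1-\tau)$. Thus, for large $m$,
$$
\mathcal K(y,y')\le\mathsf A(s)\mathsf B(s')\bigl(1-\tfrac18|\hat y-\hat y'|^2\bigr),\qquad\mathsf A=m^2s^bf_m(s),\quad\mathsf B=s^ah_m(s),
$$
with equality when $y=y'$. For large $m$ we also have $\mathsf A'\approx s^{b-1}$ and $\mathsf B'\approx s^{a-1}$. Fix such an $m$.

Put $\Psi=\int_0^s\mathsf A\dd\mathsf B$. Then $\Psi^*=\int_0^s\mathsf B\dd\mathsf A$, both are $\approx s^{ap}$, and
$$
\B(y,y')\ge\int_s^{s'}(\mathsf A-\mathsf A(s))\dd\mathsf B+\tfrac18\mathsf A(s)\mathsf B(s')|\hat y-\hat y'|^2 .
$$
By comparison with pure powers, the integral is $\gtrsim\min\{R,R'\}^{-ap}(R-R')^2/(R+R')^2$. This proves \eqref{dd} unless $\frac12\le R/R'\le2$. In that case use both terms together with $|y-y'|\le|R-R'|+R|\hat y-\hat y'|$.
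\end{proof}

\begin{lemma}\label{second}
Let $2<p<q$, $\nu>1$, $\kappa=q-p$ and $0<\delta<1$. Let $m$ be large, let $a$ be as in Lemma \ref{core}, and put
$$
M=(\Lambda/\lambda)^{1/a},\qquad\rho=a_0\Lambda^{-(q-p)/(m-1)} .
$$
Then there is a family of cells with $P=B_{\rho/(8M)}$ and $|Dw|\ge\Lambda$ on $B_{7a_0/M}$.
\end{lemma}

\begin{proof}
We modify the triple of Lemma \ref{core} to a triple $(w,\theta,\Phi)$ supported in $\bar B_M$. The cell will be
\begin{equation}\label{scale}
\Lambda M^{-1}w(My),\qquad\Lambda^{p-1}\theta(My),\qquad\Lambda^p\Phi(My).
\end{equation}
So (C1) amounts to $\B\gtrsim\D_{M^{-a}}(Dw(y),Dw(y'))$, and it suffices to check this for $y,y'\in\bar B_M$. Since $p>2$, any field $\xi$ on $\bar B_M$ with $|\xi|\lesssim R^{-a}$ and $|D\xi|\lesssim R^{-a-1}$ satisfies
\begin{equation}\label{field}
\D_{M^{-a}}(\xi(y),\xi(y'))\lesssim\mathsf d(y,y').
\end{equation}

\emph{Step 1: Cutting off.} Let $\chi_1$, $\chi_2$ be fixed cut--off functions of $|y|/M$. Here $\chi_1=1$ on $B_{M/4}$ with support in $B_{M/3}$, and $\chi_2=1$ on $B_{M/3}$ with support in $B_{M/2}$. Replace $W$ by $\chi_2W$ and $\Theta$ by $\chi_1\Theta$. Replace $\Psi$ by the compactly supported radial function with differential $\chi_1\,\mathrm d\Psi$; on $B_{M/4}$ this is $\Psi$ plus a constant $O(M^{-ap})$.

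Then $\B$ is unchanged when both points lie in $B_{M/4}$. If $\eps_0$ is small, \eqref{dd} persists when one point lies in $B_{\eps_0M}$ and the other outside $B_{M/4}$. Indeed, the value of $\Psi$ or of $\Psi^*$ at the inner point then dominates all other terms. The identity $\mathrm d\Psi=\langle\Theta,\mathrm dDW\rangle$ follows from \eqref{dd} and is preserved by the cut--off. Hence, when both points lie outside $B_{\eps_0M}$, Taylor's formula gives $\B\ge-CM^{-ap-2}|y-y'|^2$.

To compensate for this, take a smooth $\omega\ge0$ that is positive exactly on $\{\eps_0/2<|y|<1\}$. Add the rows $W_2=M^{1-a}(\omega Q)(y/M)$, with stress $C_2M^{-a(p-2)}DW_2$, and add $\frac12C_2M^{-a(p-2)}|DW_2|^2$ to the potential. This adds a nonnegative term to $\B$. By Lemma \ref{marker} and compactness, the term is at least $cC_2M^{-ap-2}|y-y'|^2$ if one of the points lies in $\{\eps_0M\le|y|\le M/2\}$. For large $C_2$ we thus have
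\begin{equation}\label{star}
\B(y,y')\gtrsim\mathsf d(y,y')\quad\mbox{if at least one of }y,y'\mbox{ lies in }\bar B_{M/2}.
\end{equation}
For the remaining pairs only $W_2$ is present, and (C1) is immediate. The divergence of the stress is $O(M^{-a(p-1)-1})$.

\emph{Step 2: Focusing.} Add the row $w_0$ with stress $\eps_1(\vartheta_{\rho,a_0}-\vartheta_{a_0,a_0})$, leaving the potential unchanged. This stress is divergence--free by \eqref{divv}. By \eqref{cone}, $\vartheta_{\rho,a_0}$ makes a nonnegative contribution to $\B$. Let $\B^-$ be $\B$ without this contribution. The bounded field $\vartheta_{a_0,a_0}$ contributes only when $y\in B_{6a_0}$ and $y'\notin B_{7a_0}$, and there $\mathsf d\gtrsim1$. So for small $\eps_1$, \eqref{star} holds for $\B^-$, and (C1) follows from \eqref{field}.

\emph{Step 3: Flattening.} By \eqref{dd}, $\langle\partial_e\Theta,\partial_eDW\rangle\gtrsim|e|^2$ near $0$. In particular $DW$ is an embedding there. For $\xi$ near $DW(0)$, let $DW(y)$ be the nearest point of the image and set
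$$
H(\xi)=\Psi(y)+\langle\Theta(y),\xi-DW(y)\rangle+C|\xi-DW(y)|^2 .
$$
For large $C$, $H$ is smooth and uniformly convex on a ball containing $DW(B_{a_1})$, for some fixed $a_1\le a_0$. Moreover $H(DW)=\Psi$ and $H'(DW)=\Theta$ on $B_{a_1}$.

Use a cut--off to interpolate between $W$ and its affine Taylor polynomial at $0$. This gives $\tilde W$, equal to $W$ outside $B_{\rho/4}$ and affine on $B_{\rho/8}$, with $|D\tilde W-DW|\lesssim\rho$ and $|D^2\tilde W|\lesssim1$. In $B_{\rho/4}$ replace $W$, $\Theta$, $\Psi$ by $\tilde W$, $H'(D\tilde W)$, $H(D\tilde W)$, keeping the additive constant from Step 1.

If both points lie in $B_{a_1}$, then (C1) follows from the convexity of $H$, as the gradients of the other rows are constant there. If one point lies in $B_{\rho/4}$ and the other outside $B_{a_1}$, then $\B^-\gtrsim1$ before the change, and the change is $O(\rho)$. So (C1) holds for large $\lambda$.

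\emph{Step 4: Size estimates.} Taking $y'\in\partial B_M$ in $\B^-$ shows that $\Phi^*\gtrsim R^{-ap}+|\vartheta_{\rho,a_0}|$ on $B_{M/2}$. Also $|\theta|\lesssim R^{-a(p-1)}+|\vartheta_{\rho,a_0}|$ and $\Phi\lesssim R^{-ap}$ on $B_M$. After the scaling \eqref{scale} these bounds give (C3) and, as in Lemma \ref{first}, the pointwise bounds in (C2) that do not involve the divergence. Since $ap<m$, they also give $\int\Phi\lesssim\Lambda^pM^{-ap}=\lambda^p$.

The scaled divergence is $O(\lambda^{p-1})=O(r\lambda^{q-1})$ outside $B_{\rho/(4M)}$. Inside this ball it is $O(M\Lambda^{p-1})$, and there $\Phi^*\gtrsim\Lambda^q$. Finally $M\Lambda^{p-1}\le r\Lambda^{q-1}$ as soon as $a(q-p)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}: Conclusion]
By Lemma \ref{tail} it suffices to prove the assertion about $Du$. The hypothesis implies $g(q-p)>1$. The cells of generation $j+1$ are smaller than those of generation $j$ by the factor $\lambda_j^{-\kappa(\nu-1)}$. In both cases below, $P$ is a cylinder or a ball whose radius is $\gtrsim\lambda^{-C/m}$, with $C$ independent of $m$. For large $m$ the balls of generation $j$ can therefore be chosen to fill a fixed proportion of $P_j$. Then $|P_{j+1}|\approx|P|\,|P_j|$, where $P$ belongs to the cell with parameter $\lambda_j$.

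\emph{Case 1: $p+\gamma(q-p)\le q-p$.} Use Lemma \ref{first} with $d=a_0$, a single neck, and
$$
1<\nu<\nu_1=\frac{g(q-1)}{1+g(p-1)} .
$$
The upper bound says exactly that $g\kappa>\nu$, and it implies $\nu<q/p$. Since $|P|\approx\Lambda^{p-q}$,
\begin{equation}\label{vol}
|P_j|=\lambda_j^{-\alpha+o(1)},\qquad\alpha=\frac{(q-p)\nu}{\nu-1}>q .
\end{equation}
Hence Proposition \ref{real} applies. By \eqref{low}, $|Du|\gtrsim\lambda_{j+1}$ over a fixed proportion of $P_j$. So $Du\notin\LL^s_\loc$ for $s>(q-p)/(\nu-1)$. As $\nu\nearrow\nu_1$ this bound tends to
$$
p+\frac{p+\gamma(q-p)}{g(q-p)-1}=p+\beta .
$$

\emph{Case 2: $p+\gamma(q-p)>q-p$.} This means $g(q-p)<p$, while $\beta_0<2/g$ now means $g(q-p)>2$. Hence $p>2$. Use Lemma \ref{second} with $1<\nu<g(q-p)$, so that $g\kappa>\nu$. We have $M^m=\lambda^{p(\nu-1)/(1-\delta)}$ and $|P|\approx(\rho/M)^m$. Therefore
$$
|P_j|=\lambda_j^{-\alpha+o(1)},\qquad\alpha=\frac p{1-\delta}+\frac m{m-1}\cdot\frac{(q-p)\nu}{\nu-1}>q ,
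$$
and Proposition \ref{real} applies. By \eqref{low}, $|Du|\gtrsim\lambda_{j+1}$ over a proportion $\gtrsim M^{-m}$ of $P_j$. So $Du\notin\LL^s_\loc$ when $s\nu>\alpha+p(\nu-1)/(1-\delta)$. For small $\delta$ and large $m$, this lower bound on $s$ is arbitrarily close to $p+(q-p)/(\nu-1)$, which tends to $p+\beta$ as $\nu\nearrow g(q-p)$.
\end{proof}

\section{Proof of Theorem \ref{th3}}

Take $\nu=\sqrt{(q-1)/(p-1)}>3$ in Lemma \ref{first}, so that $\kappa=(p-1)\nu(\nu-1)$. Since $p\ge\frac32$ we have $\kappa>\nu$. Hence $\nu<q/p$, and $(1-\gamma)\kappa>\nu$ for some $\gamma>0$. With $\alpha$ as in \eqref{vol}, put
$$
c_*=\frac\alpha\kappa=\frac{\nu+1}{\nu-1}<2\le m-1 .
$$

Choose $\rho=8\lambda^{-\kappa(\nu-1)}$ and $d=\rho\Lambda^{(q-p)/(m-1)}$. The inequality $c_*<m-1$ says precisely that $d\to0$ as $\lambda\to\infty$. Use the translates of $\vartheta_{\rho,d}$ whose axes pass through the points of $2d\,\mathbb Z^{m-1}$ with $|\bar y|\le a_0$. After rescaling to generation $j$, each neck has radius $4r_{j+1}$. Along its axis we place a row of $\approx1/\rho$ equally spaced balls of radius $2r_{j+1}$, in the same way in all necks. They fill a fixed proportion of the neck. Thus \eqref{vol} holds, and Proposition \ref{real} gives $F$ and $u$ with all the stated properties for $\Sigma=Z\times(-1,1)$, except for the dimension.

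There are $\approx|P_j|r_j^{-m}=r_j^{c_*-m+o(1)}$ balls of generation $j$, and they cover $Z$. Hence $\dim_{\mathcal H}\Sigma\le n-c_*$.

For the lower bound, let $\mathfrak m$ be the probability measure on $Z$ that gives all balls of generation $j$ the same mass $\mathfrak m_j=r_j^{m-c_*+o(1)}$. Consider a ball $B$ of radius $s\in[r_{j+1},r_j]$. It meets a bounded number of balls of generation $j$. Each of these contains $\approx\rho^{-1}d^{1-m}$ balls of generation $j+1$, and $B$ meets at most
$$
C\,\frac s{r_{j+1}}\Bigl(1+\frac s{d\,r_j}\Bigr)^{m-1}
$$
of those. If $s\ge d\,r_j$, it follows that $\mathfrak m(B)\lesssim(s/r_j)^m\mathfrak m_j$. If $s\le d\,r_j$, it follows that $\mathfrak m(B)\lesssim(s/r_{j+1})\mathfrak m_{j+1}$. Because $1<m-c_*<m$, both bounds are at most $s^{m-c_*+o(1)}$. The mass distribution principle, applied to the product of $\mathfrak m$ and Lebesgue measure on $(-1,1)$, gives $\dim_{\mathcal H}\Sigma\ge n-c_*$. \qed

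\end{document}
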